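\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\cN}{\mathcal N}

\begin{document}
\begin{center}
{\Large\bf Convergence of the form factor series\\ of the $SU(N)$ invariant Thirring model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We prove that the form factor series for the two point functions of the $SU(N)$ invariant Thirring model, summed over the particles of all ranks, converges at every non-zero Euclidean distance. This holds for every $N\ge2$ and for every solution of the form factor axioms whose degree of growth is independent of the number of particles. By means of an integral formula of hypergeometric type, we check these conditions for an infinite family of operators containing the fermion field and the currents.
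\end{abstract}

\section{Introduction}

In this paper we prove the convergence of the form factor expansion of the two point functions in the $SU(N)$ invariant Thirring model, also called the chiral Gross-Neveu model. The series in question is $U(\rho)=\sum_{l\ge0}U_l(\rho)$, where $\rho>0$ is the distance and
\begin{equation}\label{SER}
U_l(\rho)=\frac1{l!}\sum_{a_1,\dots,a_l=1}^{N-1}\int_{\R^l}
\|F_{a_1,\dots,a_l}(\theta_1,\dots,\theta_l)\|^2
\prod_{j=1}^l e^{-\rho m_{a_j}\ch\theta_j}\frac{d\theta_j}{2\pi}.
\end{equation}
A particle of rank $a$ has the mass $m_a=\sin\frac{\pi a}N$. It transforms in $V_a=\Lambda^aV$, where $V=\C^N$ has the orthonormal basis $v_0,\dots,v_{N-1}$. The form factor $F_{a_1,\dots,a_l}$ takes values in $V_{a_1}\otimes\cdots\otimes V_{a_l}$.

Set $\hbar=2\pi i/N$, and let $P$ be the permutation of $V\otimes V$. The $S$-matrix for rank $1$ is
\[
S(\beta)=S_0(\beta)\frac{\beta P-\hbar}{\beta-\hbar},\qquad
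S_0(\beta)=-\frac{\Gamma(1-v)\Gamma(1-\frac1N+v)}{\Gamma(1+v)\Gamma(1-\frac1N-v)},
\qquad v=\frac\beta{2\pi i}.
\]
Let $\zeta$ be the minimal form factor (see (\ref{ZETA})), and set
$\xi(\beta)=\zeta(\beta)\Gamma(v-\frac1N)\Gamma(1-\frac1N-v)$.
An operator is specified by the $V^{\otimes n}$-valued functions $F_n=F_{1,\dots,1}$ $(n\ge0)$. They satisfy the following axioms \cite{S,BFK1}.
\begin{itemize}
\item[(A0)] $F_n(\beta_1,\dots,\beta_n)=E_n(\beta_1,\dots,\beta_n)\prod_{r<s}\xi(\beta_r-\beta_s)$, where $E_n$ is entire.
\item[(A1)] $F_n(\dots,\beta_r,\beta_{r+1},\dots)=S(\beta_r-\beta_{r+1})F_n(\dots,\beta_{r+1},\beta_r,\dots)$, where $S$ acts on the factors $r,r+1$.
\item[(A2)] $F_n(\beta_1+2\pi i,\beta_2,\dots,\beta_n)_{w_1\cdots w_n}=\sigma_nF_n(\beta_2,\dots,\beta_n,\beta_1)_{w_2\cdots w_nw_1}$, where $|\sigma_n|=1$.
\end{itemize}
A particle of rank $a$ and rapidity $\theta$ is a bound state, represented by the string $(\theta+\frac{a-1}2\hbar,\theta+\frac{a-3}2\hbar,\dots,\theta-\frac{a-1}2\hbar)$. Substituting $l$ strings into $E_n$, $n=\sum a_j$, we set
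\begin{equation}\label{FUS}
F_{a_1,\dots,a_l}(\theta_1,\dots,\theta_l)=E_n\prod_{i<j}\xi_{a_ia_j}(\theta_i-\theta_j).
\end{equation}
Here $\xi_{ab}$ is the product of $\xi(\beta-\beta')$ over $\beta$ in the first string and $\beta'$ in the second. This is the iterated residue of $F_n$, up to a constant factor for each particle. Such factors do not affect our result. We denote by $S_{ab}(\theta):V_b\otimes V_a\to V_a\otimes V_b$ the product of the $ab$ matrices $S$ which exchanges two strings.
\begin{itemize}
\item[(A3)] $F_{a,N-a,1,\dots,1}(\theta_1,\theta_2,\beta_1,\dots,\beta_n)$ has at most a simple pole at $\theta_1=\theta_2+\pi i$, with the residue
\[
c'\,\mathbf e^{(1,2)}F_n(\beta)+c''S_{N-a,1}(\theta_2-\beta_1)\cdots S_{N-a,1}(\theta_2-\beta_n)\,\mathbf e^{(1,n+2)}F_n(\beta).
\]
Here $\mathbf e^{(i,j)}$ inserts $v_0\wedge\cdots\wedge v_{N-1}\in V_a\otimes V_{N-a}$ in the places $i,j$. The constants $c',c''$ are bounded in $n$.
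\end{itemize}
The usual axiom prescribes $c'$ and $c''$, but we do not need their values. Finally, we assume power growth in the momenta.
\begin{itemize}
\item[(A4)] There is $d\ge0$ such that, for all $n$ and $Y$, we have in $|\Im\beta_r|\le Y$
\[
\|E_n(\beta)\|\le C_{n,Y}\exp\Bigl(\frac1{2N}\sum_{r<s}|\Re(\beta_r-\beta_s)|+d\sum_r|\Re\beta_r|\Bigr).
\]
\end{itemize}
The first sum only compensates the decay of $\xi$. Nothing is assumed about the dependence of $C_{n,Y}$ on $n$.

The form factors of this model were found by Smirnov \cite S. They were studied further by Takeyama \cite T, by Babujian, Foerster and Karowski \cite{BFK1,BFK2}, and by Britton and Frolov \cite{BF}. The convergence of series such as (\ref{SER}) is an old problem of the bootstrap approach (see \cite{K2}). Kozlowski \cite{K1} solved it for the sinh-Gordon model, with the bound $\exp(-cl^2/\log^3l)$ for the $l$-th term. He also reports an unpublished proof by Smirnov for the Lee-Yang model. Both models have a single particle and a scalar $S$-matrix. We know of no published result for an $S$-matrix which is not diagonal. In our case, moreover, there are bound states for $N\ge3$. For $N\ge4$ there are also poles at which two bound states exchange constituents.

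We show that (A0)--(A4) imply
\begin{equation}\label{MAIN}
U_l(\rho)\le\exp\Bigl(-\frac{l^2}{(\log l)^\gamma}\Bigr)
\end{equation}
for any $\rho>0$, any $\gamma>2$ and all large $l$ (Theorem \ref{THM}). The proof uses the axioms alone. We move one rapidity off the real line. The positivity of the deformed Cartan matrix gives an exponentially small factor, and Cauchy's formula reduces the estimate to smaller form factors. The difficulty is that a residue may contain more complex rapidities than the function we started with. We control this by a convex function of the Euclidean momenta, which decreases at every pole.

In Section 2 we construct solutions of (A0)--(A4), at least one for each dominant weight. The integrals are those of the nested Bethe ansatz \cite{BFK1}, written with the weight functions of \cite{TV,MT}. We give the proofs because we need the growth and the poles in the precise form above. In Section 3 we determine the poles of (\ref{FUS}). In Section 4 we prove (\ref{MAIN}).

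We do not verify (A4) for the energy-momentum tensor, and we do not treat correlation functions of more than two points. For the latter in the sinh-Gordon model, see \cite{KS}. Estimates based on analytic continuation in the rapidities also occur in Lechner's construction of scalar models without bound states \cite{Le}. For that approach in the presence of bound states, see \cite{CT}.

\section{Integral formula}

We begin with the minimal form factors. For $t>0$ set $q=e^{-\pi t/N}$, $[a]=(q^a-q^{-a})/(q-q^{-1})$ and
\[
\kappa_{ab}(t)=\kappa_{ba}(t)=q^{-1}\frac{[a][N-b]}{[N]}\qquad(1\le a\le b\le N-1).
\]
The matrix $(q\kappa_{ab})$ is the inverse of $([2]\delta_{ab}-\delta_{|a-b|,1})$. Hence $(\kappa_{ab}(t))$ is positive definite for $t\ge0$. We also have $\kappa_{ab}(0)\ge1/N$, and $\kappa_{ab}=\delta_{ab}+O(q)$ as $t\to\infty$. Define
\begin{equation}\label{ZETA}
Z[\kappa](\theta)=\exp\int_0^\infty\frac{dt}t\kappa(t)\frac{1-\ch(\pi+i\theta)t}{\sh\pi t},
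\qquad\zeta_{ab}=Z[\kappa_{ab}],\qquad\zeta=\zeta_{11}.
\end{equation}
We have $\zeta_{ab}(2\pi i-\theta)=\zeta_{ab}(\theta)$ and
\begin{equation}\label{SPLIT}
\zeta_{ab}(\theta)=\Bigl(-i\sh\frac\theta2\Bigr)^{\delta_{ab}}Z[\kappa_{ab}-\delta_{ab}](\theta).
\end{equation}
In the strip $|\Im\theta-\pi|\le\pi+\frac\pi{2N}$ the second factor is holomorphic and has no zeros. The logarithm of its modulus is Lipschitz in $\Im\theta$, uniformly in $\Re\theta$. Expanding the integrand at $t=0$, we obtain in the same strip
\begin{equation}\label{ASY}
\log|\zeta_{ab}(x+iy)|=\tfrac12\kappa_{ab}(0)|x|+O(\log(2+|x|)).
\end{equation}
Near $0$ and $2\pi i$ this holds as an upper bound. For real $\theta$ we have
\begin{equation}\label{PHASE}
\frac{\zeta_{ab}(\theta)}{\zeta_{ab}(-\theta)}=(-1)^{\delta_{ab}}
\exp\Bigl(-2i\int_0^\infty\frac{dt}t(\kappa_{ab}-\delta_{ab})\sin\theta t\Bigr).
\end{equation}
For $a=b=1$ this is $S_0(\theta)$, and it continues $\zeta$ meromorphically. Note that $\kappa_{11}=1+O(q^{2N-2})$. Therefore, in the range $-(N-1)<\Re j<2N-1$, the function $\xi(j\hbar)$ has only the simple zeros $j=0,N$ and the simple poles $j=1,N-1$. The two poles merge if $N=2$. In any horizontal strip we have $|\xi(x+iy)|=e^{-|x|/2N}|x|^{O(1)}$ as $x\to\pm\infty$.

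Now fix integers $\lambda_k,p_k$ $(1\le k\le N-1)$ such that
\begin{equation}\label{DOM}
|p_k|\le\lambda_k,\qquad p_k\equiv\lambda_k\bmod2.
\end{equation}
For a given $n$, define $n_k$ by $n_0=n$, $n_N=0$ and $n_{k-1}+n_{k+1}-2n_k=\lambda_k$. If these are not all non-negative integers, we set $F_n=0$.

We use the variables $u_r=\beta_r/2\pi i$ and a complex parameter $h$ near $1/N$. Set
\begin{gather*}
\varphi(v)=\Gamma(v-\tfrac h2)\Gamma(-v-\tfrac h2),\qquad
\vartheta(v)=\Gamma(v-\tfrac h2)\Gamma(1-v-\tfrac h2),\\
\psi(v)=\Gamma(v-h)\Gamma(1-v-h).
\end{gather*}
We define functions $f^{(k)}$ and $E^{(k)}=f^{(k)}/\prod_{r<s}\psi(u_r-u_s)$ of $u_1,\dots,u_{n_k}$ by descending induction on $k$. Their components are labelled by the words $w$ which contain the letter $j$ exactly $n_j-n_{j+1}$ times $(k\le j\le N-1)$. All other components are zero.

We start from $f^{(N-1)}=1$. Let $r_1<\cdots<r_m$ $(m=n_{k+1})$ be the places of the letters greater than $k$ in $w$, and let $w'$ be the word formed by them. We set
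\begin{equation}\label{INT}
f^{(k)}_w(u)=\int\prod_{a=1}^m\Bigl(\frac{dz_a}{2\pi i}e^{\pi ip_{k+1}z_a}\phi_{r_a}(z_a)\Bigr)
\prod_{a<b}\sin\pi(z_a-z_b)\;E^{(k+1)}_{w'}(z),
\end{equation}
where
\begin{align}
\phi_r(z)&=\prod_s\varphi(z-u_s)\prod_{s<r}(z-u_s-\tfrac h2)\prod_{s>r}(z-u_s+\tfrac h2)\label{PHI1}\\
&=(-1)^{n_k-r}\varphi(z-u_r)\prod_{s<r}\vartheta(u_s-z)\prod_{s>r}\vartheta(z-u_s).\label{PHI2}
\end{align}
Each contour runs from $-i\infty$ to $i\infty$. It has the poles in $u_s+\frac h2-\Z_{\ge0}$ on its left and those in $u_s-\frac h2+\Z_{\ge0}$ on its right. Finally we set
\begin{equation}\label{EN}
E_n=c_ne^{\pi ip_0\sum_ru_r}E^{(0)},\qquad p_0=-\frac1N\sum_{k=1}^{N-1}(N-k)p_k,
\end{equation}
with constants $c_n\ne0$ to be chosen later.

\begin{lem}\label{ENT}
The integrals (\ref{INT}) converge. The functions $E^{(k)}$ are entire in $u$ and holomorphic in $h$. The functions (\ref{EN}) satisfy (A4).
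\end{lem}
\begin{proof}
We use the method of \cite[Proposition 2]{MT}. For real variables $y_{j,a}$ $(k\le j\le N-1,\ 1\le a\le n_j)$ set
\begin{align*}
Q_k={}&\sum_{r<s}|y_{k,r}-y_{k,s}|\\
&+\sum_{j>k}\Bigl(2\sum_{a<b}|y_{j,a}-y_{j,b}|-\sum_{a,r}|y_{j,a}-y_{j-1,r}|-p_j\sum_ay_{j,a}\Bigr).
\end{align*}
For real $t\ne0$, let $x_j(t)$ be the number of $a$ with $y_{j,a}/t>1$, and set $x_N=0$. Counting the pairs separated by $t$, we get
\begin{equation}\label{CUT}
Q_k=\int_\R\Bigl\{(n_k-n_{k+1})x_k-\sum_{j>k}(\lambda_j+p_j\operatorname{sgn}t)x_j-\sum_{j\ge k}(x_j-x_{j+1})^2\Bigr\}dt.
\end{equation}
If $|t|>\max_r|y_{k,r}|$, then $x_k=0$. By (\ref{DOM}) the integrand is then at most $-1$, unless all $x_j$ vanish. Thus, for fixed $y_{k,r}$, the function $Q_k$ tends to $-\infty$ linearly in the other variables.

We show by descending induction that $E^{(k)}$ is holomorphic and that, for bounded $\Re u$ and all small $\eta>0$,
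\begin{equation}\label{IND}
\|E^{(k)}(u)\|\le{\rm const.}\sup\exp\Bigl(\pi Q_k+\eta\sum_{j,a}|y_{j,a}|\Bigr).
\end{equation}
Here $y_{k,r}=\Im u_r$, and the supremum is over the other variables. For $k=N-1$ this is Stirling's formula. Assume it for $k+1$. Then (\ref{INT}) converges, and it is holomorphic unless a contour is pinched. This happens only on the hyperplanes $u_s-u_t=h-j$ $(s\ne t,\ j\ge0)$.

Replace the contours by a vertical line lying to the left of all the right poles. We pick up finitely many residues at points $u_t+\frac h2-j'$. Because of the sines, at most one variable is placed in each series $u_t+\frac h2-\Z_{\ge0}$. It contributes the factor $\Gamma(u_s-u_t-h+j')$. Hence the poles are simple. By (\ref{PHI1}),
\begin{equation}\label{PINCH}
\text{$z_a$ contributes to the pole $u_s-u_t=h$ only if $s\le r_a\le t$.}
\end{equation}
In particular, this pole is absent for $s>t$. All the remaining poles are cancelled by $\prod\psi^{-1}$, so $E^{(k)}$ is holomorphic.

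The same expansion and Stirling's formula give (\ref{IND}) when $u$ stays at a fixed distance from the hyperplanes $u_s-u_t\in\Z\cup(h+\Z)$. The maximum principle removes this restriction.

For $k=0$ we have $\sum_j(x_j-x_{j+1})^2\ge x_0^2/N$. The integrand of (\ref{CUT}) is therefore at most $x_0(n-x_0)/N+d_0x_0$, where
\[
d_0=n_0-n_1-\frac nN=\frac1N\sum_k(N-k)\lambda_k
\]
is independent of $n$. Since $|\Re\beta_r|=2\pi|\Im u_r|$, we obtain (A4) with $d=\frac12(d_0+|p_0|)+1$.
\end{proof}

\begin{lem}\label{EXC}
With $v=u_r-u_{r+1}$, we have
\begin{gather*}
f^{(k)}(\dots,u_r,u_{r+1},\dots)=\frac{vP-h}{v-h}f^{(k)}(\dots,u_{r+1},u_r,\dots),\\
f^{(k)}_{w_1w_2\cdots}(u_1+1,u_2,\dots)=(-1)^{n_{k+1}}f^{(k)}_{w_2\cdots w_1}(u_2,\dots,u_1).
\end{gather*}
\end{lem}
\begin{proof}
We use descending induction on $k$ (cf.\ \cite[Lemmas 1 and 3]{MT}). For the first relation we write $r=1$. Let $\pm$ indicate the symmetric and antisymmetric parts in the two tensor factors. The relation says that $f_+$ and $(v-h)f_-$ are symmetric in $u_1,u_2$. Equivalently, $E_+/(v-h)$ and $E_-$ are symmetric.

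If both letters are $k$, this is clear. If exactly one is $k$, the two integrands differ only in the factors $z-u_2+\frac h2$ and $z-u_1-\frac h2$. Their sum is symmetric and their difference is $v+h$. If neither letter is $k$, the only factor which is not symmetric in $u_1,u_2$ is $H=(z_1-u_2+\frac h2)(z_2-u_1-\frac h2)$. Only the part of $HE^{(k+1)}_\pm$ which is skew in $z_1,z_2$ contributes. The assertion follows from
\begin{align*}
{\rm Skew}\,H&=-(z_1-z_2)(v+h),\\
{\rm Skew}\,(z_1-z_2-h)H&=(z_1-z_2)\bigl(2z_1z_2-(u_1+u_2)(z_1+z_2)+2u_1u_2+\tfrac{h^2}2\bigr).
\end{align*}

For the second relation we use (\ref{PHI2}), $\vartheta(1-v)=\vartheta(v)$ and $\psi(1-v)=\psi(v)$. If $w_1=k$, the integrands agree up to the sign $(-1)^m$. If $w_1>k$, we replace $z_1$ by $z_1+1$ and move it to the last place. The product of the sines is unchanged. The total sign is $(-1)^{n_k+m+p_{k+1}+n_{k+2}}$, which is $(-1)^m$ by (\ref{DOM}).
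\end{proof}

Next set $M=N-k$, and specialize the first $M$ variables to $u_r=u_0+\frac{M+1-2r}2h$. Let $\Res f^{(k)}$ be the value of $f^{(k)}\prod_{r<M}(u_r-u_{r+1}-h)$ there. By Lemma \ref{EXC} it is antisymmetric in the first $M$ factors. In particular, it vanishes if $n_{N-1}=0$. A bar will indicate the functions with $n$ replaced by $n-N$.

\begin{lem}\label{DET}
If $n_{N-1}\ge1$, we have
\begin{align*}
\Res f^{(k)}={}&c(h)\,e^{\pi iu_0\sum_{j>k}(N-j)p_j}\prod_{1\le r<M<s}\vartheta(u_r-\tfrac h2-u_s)\\
&\times(v_k\wedge\cdots\wedge v_{N-1})\otimes\bar f^{(k)}(u_{M+1},\dots),
\end{align*}
where $c(h)$ is holomorphic and non-zero at $h=1/N$.
\end{lem}
\begin{proof}
The case $M=1$ is trivial. Let $M>1$, and take $h$ and the $u_s$ $(s>M)$ generic. It suffices to consider a word beginning with $N-1,N-2,\dots,k$. Then $r_a=a$ for $a<M$, and $r_a>M$ otherwise.

Each of the $M-1$ poles needs its own integration variable. Applying (\ref{PINCH}) to $r=M-1,M-2,\dots$ in turn, we see that we must take the residues at $z_a=u_a-\frac h2$ $(a<M)$. The other contours are not pinched. These $z_a$ form a string with the centre $u_0$, so the induction hypothesis applies to $E^{(k+1)}$. Compared with the integrand of $\bar f^{(k)}$, each remaining variable $z$ acquires the factor
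\[
\prod_{r=1}^M\vartheta(u_r-z)\prod_{r=2}^{M-1}\vartheta(u_r-z)\prod_{a=1}^{M-1}\frac{\sin\pi(z_a-z)}{\psi(z_a-z)}.
\]
It equals $\pi^{M-1}$, because $\vartheta(v+\frac h2)\vartheta(v-\frac h2)\sin\pi v=\pi\psi(v)$. This gives the formula. Up to a numerical factor, $c(h)$ is a product of powers of $\Gamma(-h)$, $\Gamma(jh)$ and $\Gamma(1-jh)$ with $1\le j\le N-1$.
\end{proof}

\begin{prop}\label{SOL}
For $h=1/N$ and suitable $c_n$, the functions (\ref{EN}) define a non-zero solution of (A0)--(A4).
\end{prop}
\begin{proof}
It remains to prove (A3) and the non-vanishing. We keep $h$ variable and set
\[
t_r=u_r-u_{r+1}-h\quad(r<N),\qquad t_N=u_N+1-u_1-h.
\]
Since $\sum t_r=1-Nh$, we may use $t_1,\dots,t_N$ and the mean of $u_1,\dots,u_N$ as coordinates. Set $Y=E_n\prod_{r<s,\,s>N}\xi(\beta_r-\beta_s)$, with generic $\beta_s$ $(s>N)$.

On $t_1=\cdots=t_{N-1}=0$ we apply Lemma \ref{DET}. The factor $1/\psi(u_1-u_N)$ contains $1/\Gamma(t_N)$, so $Y$ vanishes at $t=0$. At $h=1/N$ we have $\vartheta(\beta/2\pi i)={\rm const.}\,Z[-q^{-1}](\beta)$. Since $[N]\kappa_{11}=[N-1]q^{-1}$, the product
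\[
\prod_{r\le N}\zeta(\beta_r-\beta_s)\prod_{r<N}\vartheta(u_r-\tfrac h2-u_s)
\]
is a non-zero constant at $t=0$. Hence we can choose the $c_n$ successively so that
\[
\partial_{t_N}Y\big|_{t=0}=(v_0\wedge\cdots\wedge v_{N-1})\otimes F_{n-N}.
\]

By Lemma \ref{EXC} we may move $u_{a+1},\dots,u_N$ to the right end, and then to the left end with the shift $+1$. This permutes the $t_r$ cyclically and puts $t_a$ in the place of $t_N$. As $Y$ vanishes at $t=0$, only the values of the exchange matrices at $h=1/N$ enter the derivative. Thus $\partial_{t_a}Y|_{t=0}$ is the second vector in (A3), up to a phase. Now $F_{a,N-a,1,\dots,1}$ is $\xi_{a,N-a}Y$, restricted to $t_a=-t_N$ and $t_r=0$ $(r\ne a,N)$. The factor $\xi_{a,N-a}$ has a double pole at $t_a=0$. This proves (A3).

For the smallest allowed $n$, only $N'<N$ different letters occur. Lemma \ref{DET} holds with $N$ replaced by $N'$ and the same $h$, and no factor vanishes at $h=1/N$. It reduces $n$ by $N'$. Repeating this we reach $n=0$. Hence $F_n\ne0$.
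\end{proof}

If $(\lambda_k)$ is the highest weight of the vector or the adjoint representation and $(p_k)=\pm(\lambda_k)$, we obtain the highest weight components of the fermion field and of the $SU(N)$ current, respectively (cf.\ \cite{BFK2}).

\section{Bound states}

From now on $(F_n)$ is an arbitrary solution of (A0)--(A4). In terms of $E_n$, the axiom (A1) reads
\begin{equation}\label{EEX}
E_n(\dots,\beta,\beta',\dots)=\frac{\hbar-(\beta-\beta')P}{\beta-\beta'+\hbar}E_n(\dots,\beta',\beta,\dots).
\end{equation}
At $\beta-\beta'=\hbar$ this matrix is the antisymmetrizer, so (\ref{FUS}) does take values in $\bigotimes V_{a_j}$. By specialization, (A1), (A2) and (A3) hold for particles of arbitrary ranks, with the matrices $S_{ab}$.

\begin{lem}\label{RMAT}
We have $S_{ab}(\theta)=R_{ab}(\theta)\zeta_{ab}(\theta)/\zeta_{ab}(-\theta)$. The matrix $R_{ab}$ is rational, is unitary on $\R$, and satisfies $R_{ab}(\theta)R_{ba}(-\theta)=1$. Moreover, $\|R_{ab}(\theta)\|\le1$ for $\Im\theta\le0$.
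\end{lem}
\begin{proof}
By symmetry let $a\le b$. Set $k_0=(b-a)/2$ and $b_k=(\theta+k\hbar)/(\theta-k\hbar)$. We recall the spectral decomposition of the fused rational $R$-matrix \cite{KRS,ORW}. The product of the $ab$ matrices $(\beta P-\hbar)/(\beta-\hbar)$ equals $b_{k_0}b_{k_0+1}\cdots b_{k_0+a-1}R_{ab}$. Up to a sign, $R_{ab}$ is the flip composed with the operator which is equal to $b_{k_0+1}\cdots b_{k_0+j}$ on the irreducible component with two columns of lengths $b+j$ and $a-j$. These components are orthogonal, so $R_{ab}$ has the stated properties.

For $k>0$ we have $b_k=-\exp(-2i\int_0^\infty q^{2k}\sin\theta t\,dt/t)$. The scalar factor is then identified by (\ref{PHASE}) and the identity
\[
[a][b](\kappa_{11}-1)+q^{b-1}[a]=\kappa_{ab}.\qedhere
\]
\end{proof}

The poles of $S_{ab}$ lie in $\frac{\pi i}N\Z$, and $S_{ab}$ is bounded at infinity in any horizontal strip. Therefore, for small $\delta$,
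\begin{equation}\label{SB}
\|S_{ab}(\theta)\|\le
\begin{cases}1+C|\Im\theta|&\text{if }|\Im\theta|\le\frac\pi{2N},\\
\delta^{-C}&\text{if }|\Im\theta|\le3\pi,\ {\rm dist}(\theta,\frac{\pi i}N\Z)\ge\delta/2.\end{cases}
\end{equation}

We describe the relative position of strings by segments of integers. The segment $[y,y')$ stands for the string with the entries $\beta+j\hbar$ $(y\le j<y')$, where $\beta$ is common to all segments. Let the first particle be $I=[y,y+a)$ and the second $J=[0,b)$, so that $\theta_1-\theta_2=(y+\frac{a-b}2)\hbar$. The zeros and poles of $\xi$ cancel in pairs, and the order of the pole of $\xi_{ab}$ at this point is
\begin{equation}\label{ORD}
1_I(b)-1_I(0)+1_I(N-1)-1_I(N+b-1).
\end{equation}
Here $1_I$ is the indicator function. This gives all the zeros and poles of $\xi_{ab}$ in $|\Im\theta-\pi|<\pi+\frac{2\pi}N$.

\begin{lem}\label{POLE}
Consider $F_{a,b,\dots}(\theta_1,\theta_2,\dots)$ for $-\frac{2\pi}N<\Im(\theta_1-\theta_2)\le\pi$. It vanishes at $\theta_1=\theta_2$ if $a=b$. Its poles in $\theta_1-\theta_2$ are simple. They occur only in the following cases, where we also list the ``products'' of the two particles:
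\[
\begin{array}{lll}
{\rm(i)}&0<y\le b<y+a<N,&\text{products }I\cup J\text{ and, if }y<b,\ I\cap J;\\
{\rm(ii)}&y=N-a<b,&\text{product }I\cap J;\\
{\rm(iii)}&y=N-a=b,&\text{no product.}
\end{array}
\]
In the case (iii) the residue is given by (A3). In the other cases it is
\begin{equation}\label{RES}
c\oint T(z)F'(z)\,dz,
\end{equation}
taken around $z=0$. Here $F'(z)$ is the form factor in which the two particles are replaced by their products, the first product being shifted by $z$. It is holomorphic at $z=0$. The meromorphic matrix $T$ depends only on $a,b,y$, and the constant $c$ is bounded independently of the other particles.
\end{lem}
\begin{proof}
If $y\le0$, then (\ref{ORD}) is not positive, and it is $-1$ for $I=J$. If $y>0$ and $y+a<N$, it is $1_I(b)$, which gives the case (i). To pass from the sequence $(I,J)$ to $(I\cup J,I\cap J)$, we move $[0,y)$ to the left through $[y,b)$. The matrices (\ref{EEX}) involved have $\beta-\beta'\in\hbar\Z_{>0}$, so they are regular. For the pair $(I\cup J,I\cap J)$ the order (\ref{ORD}) is zero. The factors $\xi$ involving the other particles are the same for both sequences. Hence the residue is a constant matrix applied to $F'(0)$, which is of the form (\ref{RES}).

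Let $y+a\ge N$. The condition $\Im(\theta_1-\theta_2)\le\pi$ gives $y\le b$, with equality only in the case (iii). Suppose that $y<b$, and split $I$ into
\[
I_+=[N,y+a),\qquad I_0=[b,N),\qquad I_-=[y,b).
\]
We regard them as separate particles, shifted by $t+z_+$, $t$ and $t+z_-$. If $I_+$ is empty, we omit it together with $z_+$. By (\ref{ORD}), the pairs $(I_+,I_0)$ and $(I_0,I_-)$ have order one, while $(I_+,I_-)$ and $(I_\pm,J)$ have order zero. Therefore
\[
F(I,J,\dots)={\rm const.}\oint\!\!\oint F(I_+,I_0,I_-,J,\dots)\,dz_+dz_-,
\]
where the circles are fixed and $t$ is much smaller than their radii.

We exchange $I_-$ with $J$ by (A1), and move $I_+$ to the right end by (A2). Then (A3) applies to $(I_0,J)$. Thus the pole at $t=0$ is at most simple, and the residue of the integrand has two terms. Both are obtained from $F(I_+,I_-,\dots)$, which is holomorphic at $z_\pm=0$.

In the second term, the matrix which exchanges $I_-$ with $J$ cancels against the first $S$-matrix in (A3). This term is holomorphic in $z_-$, so its integral vanishes. The first term is holomorphic in $z_+$, so its integral vanishes unless $I_+$ is empty. If $I_+$ is empty, we are in the case (ii) and obtain (\ref{RES}).
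\end{proof}

In all three cases $\Im(\theta_1-\theta_2)\ge\frac{2\pi}N$. The products have the rapidities $\theta_2+\frac{y+a-b}2\hbar$ and $\theta_2+\frac y2\hbar$, which lie strictly between $\theta_2$ and $\theta_1$. To a particle of rank $a$ and rapidity $\theta$ we assign the numbers
\[
\mu_a=a(N-a),\qquad\Phi=m_a\Bigl|\sin\frac{\Im\theta}2\Bigr|.
\]

\begin{lem}\label{DEC}
When two particles in Lemma \ref{POLE} are replaced by their products, the sum of $\mu$ and the sum of $\Phi$ both decrease strictly.
\end{lem}
\begin{proof}
The ranks change from $(a,b)$ to $(y+a,b-y)$, where $y+a>\max(a,b)$ and the ranks $0$ and $N$ are dropped. The first assertion follows from the strict concavity of $\mu_a$.

Regard $\Phi$ as a function of $p=m_ae^{i\Im\theta}\in\C$, homogeneous of degree one. The function $\phi(y)=|\sin\frac y2|$ satisfies $\phi+\phi''=\frac34\phi+\delta_0$ on the circle. Hence $\Phi(p+p')\le\Phi(p)+\Phi(p')$, and the inequality is strict unless $p,p'$ lie on one ray.

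Up to a common complex factor, the vector $p$ of a segment $[y,y')$ is the chord of the unit circle from $e^{y\hbar}$ to $e^{y'\hbar}$. In the case (i) the chords of $I$ and $J$ meet. Cut them at the common point. The chord of each product is the sum of one piece of $I$ and one piece of $J$. For $I\cup J$ both pieces are non-zero, and they are not parallel. In the cases (ii) and (iii), the sum of the chords of $I$ and $J$ is the chord of $I\cap J$ and zero, respectively. The strict inequality follows in each case.
\end{proof}

\section{Convergence of the series}

For a sequence of particles $X=((a_1,\theta_1),\dots,(a_l,\theta_l))$ we write $F(X)$ for (\ref{FUS}). Set
\[
x_j=\Re\theta_j,\qquad|X|=\sum_j\mu_{a_j},\qquad W(X)=\sum_j\mu_{a_j}x_j^2.
\]
Note that $l\le|X|\le N^2l/4$. With $\varepsilon_\nu=(\nu+N)^{-2}$, we define for $A\ge1$
\[
B_A(\nu)=\sup\bigl\{\|F(X)\|e^{-AW(X)}\ ;\ |X|=\nu,\ |\Im\theta_j|\le\varepsilon_\nu\bigr\}.
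\]
This is finite by (A4) and (\ref{ORD}). The supremum of the empty set is $0$.

\begin{prop}\label{REC}
Let $\frac12<\alpha<1$. There are $c,C_0>0$ such that, for all $A\ge1$ and $\nu\ge C_0A$,
\[
B_A(\nu)\le\max_{\nu'<\nu}\,\exp\bigl(-cA^\alpha\nu^{1-\alpha}(\nu-\nu')\bigr)B_A(\nu').
\]
\end{prop}

We prepare four lemmas. Fix $A$ and $\nu$, and set
\[
L=(\nu/A)^\alpha,\qquad K=c\nu/L,\qquad\varepsilon=\varepsilon_{\nu-1},\qquad\delta=\nu^{-4}.
\]
The constant $c\le1$ is fixed in Lemma \ref{DENSE}, and $C_0$ is chosen last. By taking $C_0$ large, we can make $\nu$, $L$ and $K/(A+\log\nu)$ as large as we wish. The letter $C$ denotes constants independent of $A,\nu,c,C_0$ and $X$.

We call $X$ admissible if $|X|\le\nu$ and the following conditions hold.
\begin{itemize}
\item Each $\Im\theta_j$ is within $\varepsilon$ of some $y_j\in\frac\pi N\{0,1,\dots,2N-1\}$.
\item The particles with $y_j\ne0$, which we call raised, precede the others.
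\item ${\rm dist}(\theta_i-\theta_j,\frac{\pi i}N\Z)\ge\delta$ for $i\ne j$.
\end{itemize}
If the first particle is raised, we allow $2\varepsilon$ and $\delta/2$ in the conditions which involve it.

We set $\Phi_j=m_{a_j}\sin(y_j/2)$. Only finitely many values occur. Hence there is $0<c_0<1$, depending only on $N$, with two properties. First, the sum of the $\Phi_j$ decreases by at least $c_0$ in Lemma \ref{DEC}. Second, the tangent to the graph of $m_a\sin(y/2)$ at any $y_j\ne0$ is at least $c_0$ at $y=0$ and at $y=2\pi$. Set $D=4N^2/c_0$ and
\begin{gather*}
\Lambda(X)=D\sum_j\Phi_j+\sum_{i<j}\Phi_i\Phi_j,\\
\cN(X)=\|F(X)\|\exp\bigl(K|X|-AW(X)-K\Lambda(X)\bigr).
\end{gather*}
Let $\cN_*<\infty$ be the supremum of $\cN$ over the admissible sequences without raised particles.

For an admissible $X$ we write $a=a_1$ and $s=\sum_{j\ge2}\Phi_j$. Let $g(\theta)$ be $F(X)$ with $\theta_1$ replaced by $\theta$. By (A4) we have, with $d_1=Nd+1$,
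\begin{equation}\label{GROW}
g(\theta)=O\bigl(e^{(d_1-\frac12)|\Re\theta|}\bigr)\qquad(\Re\theta\to\pm\infty)
\end{equation}
in horizontal strips. The implied constant may depend on $X$. Since $\nu\delta<\varepsilon$, we can choose $y_*\in[-\varepsilon,\varepsilon]$ at distance at least $\delta$ from all $\Im\theta_j-y_j$ $(j\ge2)$.

\begin{lem}\label{STEP}
In the strip $-\varepsilon\le\Im\theta\le2\pi+\varepsilon$, each raised particle $j\ge2$ gives poles of $g$ of bounded order in $\theta_j+\frac{\pi i}N\Z$. The other poles are simple. They lie at points $\theta_j+iu$, where $j$ is not raised, $u\in\frac\pi N\Z$ and $|u-\pi|\le\pi-\frac{2\pi}N$. At such a pole we have
\[
\|\Res g\|\le\nu^{C(1+s)}\sup\|F(X')\|.
\]
Here $X'$ runs over admissible sequences in which the particles $1$ and $j$ are replaced by their products, the first product being shifted by some $z$ with $|z|=\delta/2$. They satisfy
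\begin{equation}\label{WEI}
1\le|X|-|X'|\le\tfrac{N^2}2,\qquad W(X')\le W(X)-\mu_ax_1^2+(\mu_a-\tfrac12)x_j^2+C.
\end{equation}
On the lines $\Im\theta=y_*$ and $\Im\theta=y_*+2\pi$ we have $\|g(\theta)\|\le\nu^{C(1+s)}\|F(X')\|$, where $X'$ is an admissible sequence in which the particle $1$ is moved to $\Re\theta+iy_*$.
\end{lem}
\begin{proof}
There are at most $Cs$ raised particles with $j\ge2$. By (\ref{SB}), moving a particle through all of them costs a factor $\nu^{Cs}$. Moving an unraised particle through all the unraised ones costs $(1+C\varepsilon)^\nu\le2$. Together with (A2), this proves the last assertion.

If $u\le\pi$, we move the particle $j$ to the second place. If $u>\pi$, we move it to the last place, and then to the first by (A2). The matrices used do not depend on $\theta$. Now Lemma \ref{POLE} applies. In (\ref{RES}) we may take the radius $\delta/2$, because the other particles are separated from $j$ by $\delta$. The products are raised and stand in front, so $X'$ is admissible. The product of $S$-matrices in (A3) again moves the unraised particle $j$, and is bounded as above.

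Finally, (\ref{WEI}) follows from Lemma \ref{DEC}. Half of the decrease of $\sum\mu$ absorbs the shift $z$.
\end{proof}

\begin{lem}\label{RAISE}
We have $\cN(X)\le\cN_*$ for every admissible $X$.
\end{lem}
\begin{proof}
We use induction on $|X|$ and, for fixed $|X|$, on the number of raised particles. We may assume that the first particle is raised. Let $\ell(y)$ be the tangent to the concave function $m_a\sin(y/2)$ at $y_1$, and set $\omega=K(D+s)\ell'$. Set
\[
\Pi(\theta)=\prod_{j\ge2,\ y_j\ne0}\ \prod_{|k|\le2N}\Bigl(\frac{\theta-\theta_j-\pi ik/N}{\theta-\theta_j+5\pi i}\Bigr)^{k_1},
\]
where $k_1$ bounds the orders of the poles due to raised particles. In the strip $y_*\le\Im\theta\le y_*+2\pi$ we have $|\Pi(\theta)/\Pi(\theta_1)|\le\nu^{Cs}$. We apply the residue theorem in this strip to
\[
\frac{g(\theta)}{\theta-\theta_1}\,\frac{\Pi(\theta)}{\Pi(\theta_1)}
\exp\bigl\{i\omega(\theta-\theta_1)-(\theta-\theta_1)^2-A\mu_a(\theta^2-\theta_1^2)\bigr\}.
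\]
This expresses $F(X)$ by two integrals and at most $2N\nu$ residues. With $x=\Re\theta$, the modulus of the exponential factor is at most
\[
\exp\bigl\{-\omega\Im(\theta-\theta_1)-(x-x_1)^2-A\mu_a(x^2-x_1^2)+CA\bigr\}.
\]

We estimate each term by Lemma \ref{STEP}. For the two integrals we set $u=0$ and $u=2\pi$. Let $\Phi'$ be the sum of $\Phi$ over the new particles of $X'$. By concavity and the choice of $c_0$, we have $\Phi'\le\ell(u)-c_0$ in all cases. Hence
\[
K\Lambda(X')-K\Lambda(X)\le K(D+s)(\Phi'-\Phi_1)+K\le\omega(u-y_1)-c_0K(D+s)+K.
\]
We also have $|\Im(\theta-\theta_1)-(u-y_1)|\le3\varepsilon$ and $|\omega|\le K(D+s)$. The change of $AW$ is compensated by the term $-A\mu_a(x^2-x_1^2)$, up to $CA$. The induction hypothesis applies to each $X'$. We obtain
\[
\cN(X)\le\cN_*\exp\bigl\{KN^2-(c_0-3\varepsilon)K(D+s)+C(1+s)(A+\log\nu)\bigr\}.
\]
Since $c_0D=4N^2$, the exponent is negative for all $s\ge0$ if $C_0$ is large.
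\end{proof}

In the next two lemmas, $X$ is admissible without raised particles, and $|X|=\nu$. We may bring any particle to the first place, at the cost of a factor $2$. Set
\[
\tilde g(\theta)=g(\theta)\Big/\prod_{j\ge2}\zeta_{aa_j}(\theta-\theta_j).
\]
By Lemma \ref{POLE}, the zeros of the denominator are cancelled. So $\tilde g$ has the same poles as $g$ in $-\varepsilon\le\Im\theta\le2\pi+\varepsilon$. By (A1), (A2) and Lemma \ref{RMAT}, $\tilde g$ satisfies the quantum Knizhnik-Zamolodchikov equation
\[
\tilde g(\theta)=R_{aa_2}(\theta-\theta_2)\cdots R_{aa_l}(\theta-\theta_l)\,\Sigma\,\tilde g(\theta+2\pi i),
\]
where $\Sigma$ is a constant unitary map. Therefore
\begin{equation}\label{CON}
\begin{aligned}
\|\tilde g(\theta)\|&\le\|\tilde g(\theta+2\pi i)\|&&(\Im\theta\le-\varepsilon),\\
\|\tilde g(\theta+2\pi i)\|&\le\|\tilde g(\theta)\|&&(\Im\theta\ge\varepsilon).
\end{aligned}
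\end{equation}

\begin{lem}\label{DENSE}
If $\max_j|x_j|\le L$, then $\cN(X)\le\frac12\cN_*$.
\end{lem}
\begin{proof}
Set $\eta=\pi/N$. The function
\[
\Omega_{ab}(x+iy)=\int_0^\infty\frac{\kappa_{ab}(t)\,dt}{t\sh\pi t}
\Bigl(1-\frac{\ch(\pi-\eta)t}{\ch\eta t}\ch yt\cos xt\Bigr)
\]
is harmonic for $|y|<2\eta$. For $|y|\le\frac32\eta$ it is uniformly Lipschitz in $y$ and grows at most linearly in $x$. We have
\begin{equation}\label{BV}
\Omega_{ab}(x\pm i\eta)=\log|\zeta_{ab}(x+i\eta)|=\log|\zeta_{ab}(x+2\pi i-i\eta)|.
\end{equation}
Set
\begin{gather*}
G_{ab}(x)=\Omega_{ab}(x)-\log|\zeta_{ab}(x+2i\varepsilon)|=\int_0^\infty\kappa_{ab}(t)\chi(t)\cos xt\,dt,\\
\chi(t)=\frac1{t\sh\pi t}\Bigl(\ch(\pi-2\varepsilon)t-\frac{\ch(\pi-\eta)t}{\ch\eta t}\Bigr).
\end{gather*}
The function $\chi$ is positive, and it is bounded below on $(0,1]$ uniformly in $\nu$. Moreover $G_{aa}(0)\le C\log\nu$.

Put $e_a(t)=\sum_{j:a_j=a}e^{itx_j}$. For $0<t\le1/L$ we have $\Re\sum_ae_a(t)\ge l\cos1$. Since $(\kappa_{ab})$ is positive definite,
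\[
\sum_{i,j}G_{a_ia_j}(x_i-x_j)=\int_0^\infty\chi(t)\sum_{a,b}\kappa_{ab}(t)e_a(t)\overline{e_b(t)}\,dt\ge\frac{c_1l\nu}L,
\]
where $c_1>0$ depends only on $N$. Hence we can choose the first particle so that
\[
\sum_{j\ge2}G_{aa_j}(x_1-x_j)\ge\frac{c_1\nu}L-C\log\nu.
\]

By Lemma \ref{STEP} and (\ref{CON}), $\tilde g$ is holomorphic in the strip $|\Im\theta-y_*|\le\eta$. There the function
\[
\log\|\tilde g(\theta)\|+\sum_{j\ge2}\Omega_{aa_j}(\theta-\theta_j)-A\mu_a\Re\theta^2
\]
is subharmonic, and it tends to $-\infty$ at infinity.

We use (\ref{SPLIT}), $l\varepsilon\le1$, and the fact that $|\sh\frac{x+iy}2|$ increases with $|y|$ for $|y|\le\pi$. They show that the value at $\theta_1$ is at least
\[
\log\|F(X)\|+\sum_{j\ge2}G_{aa_j}(x_1-x_j)-A\mu_ax_1^2-C.
\]
On the upper edge, (\ref{BV}) shows that the value is at most $\log\|g(\theta)\|-A\mu_a(\Re\theta)^2+CA$. On the lower edge the same holds with $g(\theta+2\pi i)$, by (\ref{CON}). These are form factors of admissible sequences with one raised particle, for which $\Lambda\le D$. The maximum principle and Lemma \ref{RAISE} give
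\[
\cN(X)\le\cN_*\exp\bigl(-c_1\nu/L+DK+C(A+\log\nu)\bigr).
\]
We choose $c=\min(1,c_1/2D)$. Then the exponent tends to $-\infty$ as $C_0\to\infty$.
\end{proof}

\begin{lem}\label{FAR}
If $\max_j|x_j|\ge L$, then $\cN(X)\le\frac12\cN_*$.
\end{lem}
\begin{proof}
We bring the particle with the largest $|x_j|$ to the first place. Suppose that $x_1>0$. The other case is symmetric. Set $\tau=\frac12\sum_{j\ge2}\kappa_{aa_j}(0)$. Then $\tau\ge(l-1)/2N\ge d_1+2$ for large $C_0$. By (\ref{GROW}) and (\ref{ASY}), we have $\tilde g(\theta)=O(e^{(d_1-\tau)|\Re\theta|})$ for $-\varepsilon\le\Im\theta\le2\pi+\varepsilon$.

By (\ref{CON}), this bound holds uniformly in $\Im\theta$. For the same reason, every pole of $\tilde g$ in $\C$ is a translate by $2\pi i\Z$ of a pole $\theta_j+iu$ in Lemma \ref{STEP}. It is simple, and its residue is not larger in norm. We integrate
\[
\tilde g(\theta)\,e^{(\tau-d_1-2)(\theta-\theta_1)}\frac{\sh(\theta-\theta_1)}{(\theta-\theta_1)^2}
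\]
along the lines $\Im\theta=\frac\pi N\pm2\pi k$. The integrals are $O(k^{-2})$. Letting $k\to\infty$, we get
\[
\|\tilde g(\theta_1)\|\le C\sum_{j,u}e^{-(\tau-d_1-3)(x_1-x_j)}\|\Res_{\theta_j+iu}\tilde g\|.
\]
On the other hand, (\ref{ASY}) gives
\[
\prod_{k\ge2}\Bigl|\frac{\zeta_{aa_k}(\theta_1-\theta_k)}{\zeta_{aa_k}(\theta_j+iu-\theta_k)}\Bigr|
\le\exp\bigl(\tau(x_1-x_j)+C\nu\log x_1\bigr).
\]
Hence $\|F(X)\|\le e^{C(x_1+\nu\log x_1)}\max_{j,u}\|\Res_{\theta_j+iu}g\|$.

We apply Lemmas \ref{STEP} and \ref{RAISE}. Here $\Lambda(X')\le2D+1$, and $W(X')\le W(X)-\frac12x_1^2+C$ by (\ref{WEI}). Since $K\le\nu$, we obtain
\[
\cN(X)\le\cN_*\exp\bigl(-\tfrac12Ax_1^2+C(A+x_1+\nu\log x_1)\bigr).
\]
From $x_1\ge L$ we have $Ax_1^2\ge\nu x_1^{2-1/\alpha}$, and $2-1/\alpha>0$. Therefore the exponent tends to $-\infty$ as $C_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{REC}]
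By Lemmas \ref{DENSE} and \ref{FAR}, the supremum $\cN_*$ does not change if we omit the sequences with $|X|=\nu$. Since $\varepsilon\le\varepsilon_{\nu'}$ for $\nu'<\nu$, we have
\[
\cN_*\le\max_{\nu'<\nu}e^{K\nu'}B_A(\nu').
\]
For $|X|=\nu$, we apply the maximum principle to $F(X)\exp(-A\sum\mu_{a_j}\theta_j^2)$ in the product of the strips $|\Im\theta_j|\le\varepsilon_\nu+j\delta$. We have $\varepsilon_\nu+\nu\delta\le\varepsilon$ for large $\nu$. Hence the points of the distinguished boundary are admissible. As $e^{A\nu\varepsilon^2}\le2$, the two lemmas give $e^{K\nu}B_A(\nu)\le\cN_*$. This is the assertion, because $K=cA^\alpha\nu^{1-\alpha}$.
\end{proof}

We can now prove the main result.

\begin{theo}\label{THM}
Let $N\ge2$, and let $(F_n)$ satisfy (A0)--(A4). For any $\rho>0$ and $\gamma>2$, all the terms (\ref{SER}) are finite, and
\[
U_l(\rho)\le\exp\bigl(-l^2/(\log l)^\gamma\bigr)
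\]
for sufficiently large $l$. In particular, the series $U(\rho)$ converges absolutely and is holomorphic in $\Re\rho>0$. This applies to all the operators of Proposition \ref{SOL}.
\end{theo}
\begin{proof}
We have $\nu^{2-\alpha}-\nu'^{\,2-\alpha}\le2\nu^{1-\alpha}(\nu-\nu')$. By Proposition \ref{REC} and induction, the quantity $B_A(\nu)\exp(\frac c2A^\alpha\nu^{2-\alpha})$ is at most its maximum over $\nu<C_0A$. Taking $A=1$, we see that $B_1$ is bounded. Since $B_A\le B_1$, we get for all $A\ge1$ and all real $X$
\[
\|F(X)\|\le C\exp\bigl(CA^2+AW(X)-\tfrac c2A^\alpha l^{2-\alpha}\bigr).
\]
Moreover, there is $C_\rho$ such that
\[
\int_\R\exp(2A\mu_ax^2-\rho m_a\ch x)\,dx\le\exp\bigl(C_\rho A\log^2(2+A)\bigr).
\]
Choose $\alpha$ close to $\frac12$ and $p>2/(1-\alpha)$ so that $p\alpha<\gamma$. With $A=l/(\log l)^p$, we obtain for large $l$
\[
\log U_l(\rho)\le\frac{C'_\rho\,l^2}{(\log l)^{p-2}}-\frac{c\,l^2}{(\log l)^{p\alpha}}.
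\]
Since $p\alpha<p-2$ and $p\alpha<\gamma$, the theorem follows.
\end{proof}

By the Cauchy-Schwarz inequality, the series for two different operators satisfying (A0)--(A4) also converges absolutely.

\begin{thebibliography}{BFK2}
\bibitem[BFK1]{BFK1} H. Babujian, A. Foerster and M. Karowski, The nested $SU(N)$ off-shell Bethe ansatz and exact form factors, J. Phys. A {\bf 41} (2008), 275202; hep-th/0611012.
\bibitem[BFK2]{BFK2} H. Babujian, A. Foerster and M. Karowski, Exact form factors of the $SU(N)$ Gross-Neveu model and $1/N$ expansion, Nucl. Phys. B {\bf 825} (2010), 396--425; arXiv:0907.0662.
\bibitem[BF]{BF} S. Britton and S. Frolov, Free field representation and form factors of the chiral Gross-Neveu model, arXiv:1305.6252.
\bibitem[CT]{CT} D. Cadamuro and Y. Tanimoto, Wedge-local fields in integrable models with bound states, arXiv:1502.01313.
\bibitem[K1]{K1} K. K. Kozlowski, On convergence of form factor expansions in the infinite volume quantum Sinh-Gordon model in 1+1 dimensions, Invent. Math. {\bf 233} (2023), 725--827.
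\bibitem[K2]{K2} K. K. Kozlowski, Bootstrap approach to 1+1 dimensional integrable quantum field theories: the case of the Sinh-Gordon model, Proc. ICM 2022; arXiv:2112.14274.
\bibitem[KS]{KS} K. K. Kozlowski and A. Simon, On multipoint correlation functions in the Sinh-Gordon 1+1 dimensional quantum field theory, arXiv:2502.03894.
\bibitem[KRS]{KRS} P. Kulish, N. Reshetikhin and E. Sklyanin, Yang-Baxter equation and representation theory I, Lett. Math. Phys. {\bf 5} (1981), 393--403.
\bibitem[Le]{Le} G. Lechner, Construction of quantum field theories with factorizing S-matrices, Commun. Math. Phys. {\bf 277} (2008), 821--860.
\bibitem[MT]{MT} T. Miwa and Y. Takeyama, The integral formula for the solutions of the quantum Knizhnik-Zamolodchikov equation associated with $U_q(\widehat{sl}_n)$ for $|q|=1$, arXiv preprint (1999).
\bibitem[ORW]{ORW} E. Ogievetsky, N. Reshetikhin and P. Wiegmann, The principal chiral field in two dimensions on classical Lie algebras, Nucl. Phys. B {\bf 280} (1987), 45--96.
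\bibitem[S]{S} F. A. Smirnov, {\it Form factors in completely integrable models of quantum field theory}, World Scientific, 1992.
\bibitem[T]{T} Y. Takeyama, Form factors of $SU(N)$ invariant Thirring model, Publ. RIMS {\bf 39} (2003), 59--116.
\bibitem[TV]{TV} V. Tarasov and A. Varchenko, Geometry of $q$-hypergeometric functions as a bridge between Yangians and quantum affine algebras, Invent. Math. {\bf 128} (1997), 501--588.
\end{thebibliography}
\end{document}
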